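\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{Accumulation of eigenvalues of convolution operators with potentials: a Monge--Amp\`ere Weyl law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\begin{quote}
\noindent{\bf Abstract.} A convolution operator perturbed by a potential with a flat maximum can have infinitely many eigenvalues above its essential spectrum. We find their leading asymptotics, in every dimension, for rapidly decaying symbols. Weyl's law holds if the decay is subexponential, and the leading term is universal if it is superexponential. For exponential decay the phase volume has to be replaced by the complex Monge--Amp\`ere mass of an extremal plurisubharmonic function. This case requires either the set of maxima or the decay rate to be convex, and it includes symbols that change sign. The results extend Widom's 1964 theorems from an interval to $\R^d$. They rest on a general Weyl law for exponentially small eigenvalues. That law also gives the exponential asymptotics for time--frequency limiting operators in any dimension, and a Fourier duality for Monge--Amp\`ere masses.

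\medskip
\noindent{\bf Keywords:} convolution operator, potential, discrete spectrum, Weyl law, complex Monge--Amp\`ere measure, time--frequency limiting.

\medskip
\noindent{\bf Mathematics Subject Classification:} 47G10, 45C05, 35P20, 32U20.
\end{quote}}

\section{Introduction}

This paper is concerned with the discrete spectrum of the operator
\begin{equation}\label{L}
(\cL u)(x)=\int_{\R^d}a(x-y)u(y)\,dy+V(x)u(x)
\end{equation}
in $L_2(\R^d)$, where the kernel is integrable and Hermitian, and the potential is real, continuous and tends to zero at infinity. Such operators govern the density of a population in the continuous contact model \cite{KKP,KMV}. The eigenvalues above the essential spectrum correspond to the fastest growing modes.

Borisov, Piatnitski and Zhizhina \cite{BPZ} determined the essential spectrum of $\cL$. They also showed that a flat extremum of $V$ can create infinitely many eigenvalues, however fast $V$ decays. Further sufficient conditions for this effect are given in \cite{BPZ2}. These results leave open how the eigenvalues are distributed, and the upper bound for their number in \cite{BPZ} is infinite in this situation. Our aim is to find the distribution.

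If $V$ attains its maximum on a set $K$ with interior points, the question is close to a classical one: how fast do the eigenvalues of a convolution operator on $K$ tend to zero? For symbols of power decay the answer is Weyl's law \cite{W1,BS}. For analytic kernels the eigenvalues are exponentially small and the phase volume no longer counts them. Widom \cite{W2} solved the problem when $K$ is an interval and found three regimes, with elliptic integrals in the critical one.

The same difficulty arises for the time--frequency limiting operator. Its exponentially small eigenvalues are known on an interval, thanks to the prolate spheroidal differential equation \cite{Sl,W2,BK}. For general sets in $\R^d$ there are asymptotic formulae at a fixed level \cite{La,So} and non-asymptotic estimates, see e.g. \cite{MRS}. To our knowledge the exact asymptotics at exponentially small levels have not been known.

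We prove a Weyl law for exponentially small eigenvalues in any dimension. The phase volume is replaced in it by the Monge--Amp\`ere mass of the solution to an obstacle problem in $\C^d$. One of the two weights, in position or in momentum, has to be logarithmically concave. The other has an arbitrary continuous exponent and may change sign.

The closest earlier work is in complex analysis. Monge--Amp\`ere capacity governs the Kolmogorov widths of bounded holomorphic functions, as conjectured by Zakharyuta and proved by Nivoche \cite{Ni}; see also \cite{BN}. The main external tool we use is the theorem of Berman and Boucksom \cite{BB} on volumes of balls of weighted polynomials. Its use for comparing two norms on the sections of a line bundle is known \cite{CM,Fi}, and Lemma~\ref{lmper} is a version of that argument. What we add is a passage from this finite-dimensional setting to operators on $\R^d$, accurate up to exponentially small errors.

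\section{Problem setup and main results}

We write $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$ and $D=-i\nabla$. Let $a\in L_1(\R^d)$ with $a(-x)=\overline{a(x)}$, and let $V$ be real and continuous with $V\to0$ at infinity. Then $\cL=A+V$, where $A=\hat a(D)$. Put $a_{\max}=\sup\hat a$ and $V_{\max}=\sup V$, and assume throughout that
\[
V_{\max}>a_{\max}.
\]
The upper edge of the essential spectrum is then $V_{\max}$ \cite{BPZ}. We denote
\[
W:=V_{\max}-V,\qquad K:=\{W=0\},\qquad \eta:=e^{-2\lambda},
\]
and let $N(\lambda)$ be the number of eigenvalues of $\cL$ greater than $V_{\max}+\eta$, counted with multiplicity.

Points of $\C^d$ are written $z=x+iy$, and psh means plurisubharmonic. For a locally bounded psh function $v$ we use the Monge--Amp\`ere measure
\[
\MA(v):=\frac1{d!}\Big(\frac i\pi\,\partial\bar\partial v\Big)^d .
\]
Thus $\MA(v)=(2\pi)^{-d}\det(\nabla^2v)\,dx\,dy$ if $v$ is a smooth convex function of $y$ alone. The support function of a convex body $S$ is denoted by $h_S$. A compact set in $\R^d$ is called \emph{fat} if it is a union of congruent copies of one non-degenerate closed parallelepiped. Convex bodies and closures of bounded Lipschitz domains are fat.

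We begin with the general law. Let $S\subset\R^d$ be a convex body, $\psi$ a continuous convex function on $S$, $F\subset\R^d$ a fat set and $\phi\in C(F)$. Define
\begin{gather}
w(y):=\max_{\xi\in S}\big(-y\cdot\xi-\psi(\xi)\big),\notag\\
U:=\sup\big\{v\text{ psh on }\C^d:\ v(x+iy)\le w(y)\text{ on }\C^d,\ \ v\le\phi\text{ on }F\big\}.\label{U}
\end{gather}
The function $U$ is psh and locally bounded, see Section~\ref{secext}, and we let $\nu:=\MA(U)$. For $k\in\mathbb N$ put $g_k(\xi):=e^{-k\psi(\xi/k)}$ on $kS$ and $g_k:=0$ elsewhere.

\begin{theorem}\label{thW}
Let $b_k$ be real measurable functions vanishing outside $F$, and let $O_\pm$ be relatively open subsets of $F$. Assume that, as $k\to\infty$,
\begin{equation}\label{b}
\begin{aligned}
|b_k|&\le e^{-2k\phi+o(k)}&&\text{uniformly on }F,\\
\pm b_k&\ge e^{-2k\phi-o(k)}&&\text{uniformly on compact subsets of }O_\pm.
\end{aligned}
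\end{equation}
Then the number $\fn_k$ of eigenvalues of $g_k(D)b_kg_k(D)$ greater than $1$ satisfies
\begin{align*}
\liminf_{k\to\infty}k^{-d}\fn_k&\ge\nu\big(\{x\in O_+:\ \phi(x)<w(0)\}\big),\\
\limsup_{k\to\infty}k^{-d}\fn_k&\le\nu\big(\{x\in F\setminus O_-:\ \phi(x)\le w(0)\}\big).
\end{align*}
The right-hand sides coincide if $F\setminus(O_+\cup O_-)$ lies in an algebraic hypersurface and $\{\phi=w(0)\}$ has zero Lebesgue measure.
\end{theorem}

We return to $\cL$. Below $p$ is a continuous positively homogeneous function on $\R^d$, positive away from the origin. If $p$ is convex and of degree one, we introduce the tube domain
\[
\cT_p:=\{x+iy:\ -y\cdot\xi<p(\xi)\text{ for all }\xi\ne0\}
\]
and, for a fat set $K$, the relative extremal function and the capacity
\begin{gather*}
\omega_K:=\sup\{v\text{ psh on }\cT_p:\ v\le0,\ \ v\le-1\text{ on }K\},\\
\Cp(K,\cT_p):=\MA(\omega_K)(K).
\end{gather*}

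\begin{theorem}\label{thE}
Let $p$ be of degree one.
\begin{enumerate}
\item Assume that $K$ is fat, $p$ is convex, $\hat a>0$, and $\log\hat a(\xi)=-2p(\xi)+o(|\xi|)$ as $\xi\to\infty$. Then
\[
\lim_{\lambda\to\infty}\lambda^{-d}N(\lambda)=\Cp(K,\cT_p).
\]
\item Assume that $K$ is a convex body, and let $\sigma\not\equiv0$ be a real homogeneous polynomial. Suppose that, as $\xi\to\infty$,
\[
|\hat a(\xi)|\le e^{-2p(\xi)+o(|\xi|)},\qquad
\hat a(\xi)\operatorname{sign}\sigma(\xi)\ge e^{-2p(\xi)-o(|\xi|)},
\]
the second bound being uniform on compact sets of directions where $\sigma\ne0$. Then
\[
\lim_{\lambda\to\infty}\lambda^{-d}N(\lambda)=\MA(U)\big(\{x\in\R^d:\ \sigma(x)>0,\ p(x)<1\}\big),
\]
where $U:=\sup\{v\text{ psh on }\C^d:\ v\le h_K(y),\ v\le p-1\text{ on }\R^d\}$.
\end{enumerate}
\end{theorem}

The next two theorems describe the regimes on either side of the exponential one. No convexity is needed in them.

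\begin{theorem}\label{thS}
Let $\hat a>0$ and $\log\hat a(\xi)\sim-2p(\xi)$ as $\xi\to\infty$, where $p$ is of degree $\gamma\in(0,1)$. Then
\[
\lim_{\lambda\to\infty}\lambda^{-d/\gamma}N(\lambda)=(2\pi)^{-d}\,|K|\,|\{p<1\}|.
\]
\end{theorem}

\begin{theorem}\label{thF}
Let $\hat a>0$ and $\log\log(1/\hat a(\xi))\sim\gamma\log|\xi|$ as $\xi\to\infty$, with $\gamma>0$. Assume either that $K$ has an interior point, and put $\beta:=\infty$, or that $K=\{x_0\}$ and
\[
\log\log\frac1{W(x)}\sim\beta\log\frac1{|x-x_0|}\quad\text{as }x\to x_0,\qquad\beta>0 .
\]
If $\kappa:=\gamma^{-1}-\beta^{-1}<1$, then
\[
N(\lambda)\sim\frac1{d!}\left(\frac{\lambda}{(1-\kappa)\log\lambda}\right)^d,\qquad\lambda\to\infty .
\]
\end{theorem}

Our last result concerns time--frequency limiting. For a fat set $F$, a convex body $S$ and $t>0$, let $M_t(F,S):=\MA(U_t)(F)$, where
\[
U_t:=\sup\{v\text{ psh on }\C^d:\ v\le h_S(y),\ \ v\le-t\text{ on }F\}.
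\]

\begin{theorem}\label{thTF}
For every $t>0$, the number of eigenvalues of $\one_F\one_{kS}(D)\one_F$ greater than $e^{-2kt}$ equals $M_t(F,S)k^d+o(k^d)$. If $F$ is also convex, then
\[
M_t(F,S)=M_t(S,F).
\]
\end{theorem}

\section{Discussion of main results}

The classical prediction for $k^{-d}\fn_k$, when $b_k>0$, is $(2\pi)^{-d}$ times the volume of the region $\{\phi(x)+\psi(\xi)<0\}$. At exponentially small levels, states living outside this region also contribute, through their tails. The functions in the range of $g_k(D)$ are entire and grow like $e^{kw(y)}$. The obstacle problem \eqref{U} describes how small such functions can be on $F$, and so accounts for the tails.

Let $d=1$, $K=[-1,1]$ and $\hat a(\xi)=e^{-b|\xi|}$. The capacity in Theorem~\ref{thE} is that of a slit in a strip, and
\[
\lim_{\lambda\to\infty}\frac{N(\lambda)}\lambda=\frac2\pi\,\frac{\mathbf K(\tanh(\pi/b))}{\mathbf K(\operatorname{sech}(\pi/b))},
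\]
where $\mathbf K$ is the complete elliptic integral. This is Widom's constant \cite{W2}. It is equivalent to the Weyl constant $4/(\pi b)$ as $b\to0$, but it decays only like $1/\log b$ as $b\to\infty$. Thus Theorem~\ref{thS} fails for $\gamma=1$.

The kernel $a(x)=\prod_j(1+x_j^2)^{-1}$ appears, up to sign, in \cite{BPZ}. For any fat $K$ its eigenvalues $E_n$ satisfy
\[
\log(E_n-V_{\max})\sim-2\big(n/\Cp(K,\cT)\big)^{1/d},\qquad \cT=\{\max_j|y_j|<\tfrac12\}.
\]
The capacity is positive, because the lower bound in the proof of Theorem~\ref{thS} remains valid for $\gamma=1$. The second part of Theorem~\ref{thE} covers indefinite symbols such as $(\xi_1^2-2\xi_2^2)e^{-|\xi|}$. As a variant of another example in \cite{BPZ}, take $d=1$, $a=(1+x^2)^{-1}$ and $V=5(1-e^{-1/x^2})$. Then $\kappa=1/2$, and Theorem~\ref{thF} gives $\log(E_n-5)\sim-n\log n$.

The first part of Theorem~\ref{thE} is a counterpart of the width theorem \cite{Ni,BN} for an unbounded tube. The second part and Theorem~\ref{thTF} need more, since there the functions are restricted only by their growth at infinity. The identity $M_t(F,S)=M_t(S,F)$ relates two different nonlinear obstacle problems, and we know no proof of it that avoids spectral theory. Theorems~\ref{thS} and~\ref{thF} are proved by classical methods.

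The proofs use only that $\hat a$ and $V$ are continuous and vanish at infinity. Hence the results transfer to the case $a_{\max}>V_{\max}$ by the Fourier transform, and to the lower edge by passing to $-\cL$. Two cases are not treated here: exponential decay with neither $K$ nor $p$ convex, and an isolated maximum with $\kappa\ge1$. Convexity of $S$ cannot simply be dropped in Theorem~\ref{thW}, since $w$ depends only on its convex hull.

\section{Extremal functions}\label{secext}

We use the following standard properties of $\MA$ on locally bounded psh functions \cite{BT,GZ}.
\begin{itemize}
\item[(M1)] $\MA$ is weakly continuous along decreasing sequences with a locally bounded limit. If $v_j,v_j'$ are locally uniformly bounded and $v_j-v_j'\to0$ locally uniformly, then $\MA(v_j)-\MA(v_j')\to0$ weakly.
\item[(M2)] $\MA(v)$ does not charge pluripolar sets.
\item[(M3)] If $v\le v'$, then $\MA(v)\le\MA(v')$ on $\{v=v'\}$.
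\item[(M4)] If $v$ is the largest psh function below a lower semicontinuous obstacle, possibly with a growth condition at infinity, then $\MA(v)$ vanishes on the open set where $v$ lies strictly below the obstacle.
\end{itemize}

\begin{lemma}\label{lmreg}
Let a family of psh functions be uniformly bounded above near a fat set $F$, and let its members satisfy $v\le\phi$ on $F$, where $\phi\in C(F)$. Then the upper semicontinuous regularization of their supremum is at most $\phi$ on $F$.
\end{lemma}

\begin{proof}
Given $x\in F$ and $\e>0$, take a small parallelepiped $\Pi\subset F$ containing $x$ on which $\phi\le\phi(x)+\e$. After an affine change of variables, $\Pi=[0,1]^d$ and the family is bounded above on the polydisc of radius $2$. Let $\varpi$ be the harmonic measure of the circle $|\zeta|=2$ in the disc slit along $[0,1]$. It is continuous and vanishes on the slit. The two-constants theorem, applied in each variable in turn, gives $v\le\phi(x)+\e+C\sum_j\varpi(z_j)$ for all members of the family.
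\end{proof}

Consequently the regularization of $U$ is admissible in \eqref{U}, so $U$ is psh. Also $w-C\le U\le w$. The same argument applies to the other envelopes in this paper.

A translation of $S$ and $\psi$ conjugates the operator in Theorem~\ref{thW} by a modulation, and adds a linear function of $y$ to $w$ and $U$. We therefore assume that $0$ is an interior point of $S$. We fix an integer $q$ such that $2S$ lies in the interior of the simplex
\[
P:=\Big\{\xi:\ \xi_j\ge-q\text{ for all }j,\ \ \sum_j\xi_j\le q\Big\}.
\]
Let $y_1,y_2,\dots$ be a dense sequence of distinct points of $\R^d\setminus\{0\}$, and put
\[
\psi_n(\xi):=\max_{j\le n}\big(-y_j\cdot\xi-w(y_j)\big),\qquad
w_n(y):=\max_{\xi\in P}\big(-y\cdot\xi-\psi_n(\xi)\big).
\]
By convex duality, $\psi_n$ increases to $\psi$ on $S$ and to $+\infty$ outside $S$. Hence $w_n$ decreases to $w$. Moreover, $w_n(y_j)=w(y_j)$ for $j\le n$. Let $U_n$ be the envelope \eqref{U} with $w_n$ in place of $w$. The decreasing limit of $U_n$ is admissible in \eqref{U} and is at least $U$. Thus
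\begin{equation}\label{Un}
U_n\downarrow U .
\end{equation}

We now introduce a periodic problem. Let $L$ be an integer with $F\subset(-\pi L,\pi L)^d$. In the cylinder $X:=\C^d/2\pi L\Z^d$ consider the tori $T_j:=\{y=y_j\}$ and the disjoint union
\[
Y:=F\cup T_1\cup\dots\cup T_n .
\]
For $\Phi\in C(Y)$ let $U^\Phi$ be the supremum of all psh functions $v$ on $X$ such that $v-h_P(-y)$ is bounded above and $v\le\Phi$ on $Y$.

For such $v$ the function $m(y):=\max_xv(x+iy)$ is convex. Its conjugate $\sup_y(-y\cdot\xi-m(y))$ is infinite outside $P$. If $\Phi\le w(y_j)+c$ on each $T_j$, the conjugate is at least $\psi_n-c$, and therefore
\begin{equation}\label{vwn}
v\le w_n+c .
\end{equation}
Lemma~\ref{lmreg} applies locally to each part of $Y$. It shows that $U^\Phi$ is psh and $U^\Phi\le\Phi$ on $Y$. By (M4), the measure $\MA(U^\Phi)$ is carried by $\{z\in Y:U^\Phi=\Phi\}$.

Fix an open ball $\mathcal B\subset\C^d$ containing $F$.

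\begin{lemma}\label{lmenv}
For every $n$ and $\e>0$ the following holds for all large $L$. If $\Phi=w(y_j)$ on $T_j$ and $|\Phi-\phi|\le\e$ on $F$, then
\[
U_n-2\e\le U^\Phi\le U_n+\e\quad\text{on }\mathcal B .
\]
\end{lemma}

\begin{proof}
By \eqref{vwn}, the lift of $U^\Phi-\e$ to $\C^d$ is admissible for $U_n$. This gives the upper bound.

For the lower bound put
\[
\varrho(z):=\sum_{j=1}^d\log\Big|\frac{\sin\delta z_j}{\delta z_j}\Big|-C .
\]
Since $\varrho\le\delta\sum_j|\operatorname{Im}z_j|-C$, we can choose $\delta$ small and $C$ large so that $\varrho\le w$ everywhere, $\varrho\le\phi$ on $F$, and $\varrho$ is bounded on $\mathcal B$. For small $t>0$ the function $v:=(1-t)U_n+t\varrho$ is admissible for $U_n$, and $v\ge U_n-\e$ on $\mathcal B$. Also $v(z+x')\to-\infty$, locally uniformly in $z$, as $x'\to\infty$ in $\R^d$. Hence
\[
\sup_{x'\in2\pi L\Z^d}v(z+x')
\]
is a periodic psh function. It is at most $w_n$, and for large $L$ it is at most $\phi$ on $F$. After subtracting $\e$ it is admissible for $U^\Phi$.
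\end{proof}

\section{Weyl law for exponentially small eigenvalues}

In this section we prove Theorems~\ref{thW} and~\ref{thTF}. We first solve the periodic problem and then compare it with the problem in $\R^d$. By $\ind$ we denote the maximal dimension of a subspace on which a Hermitian form, or a self-adjoint operator, is strictly positive.

\subsection{The periodic problem}

Let $\cP_k$ be the span of the functions $e^{i\xi\cdot z}$ with $\xi\in kP\cap L^{-1}\Z^d$. We equip $Y$ with $d$-dimensional Lebesgue measure and put $\|u\|_{k\Phi}^2:=\int_Y|u|^2e^{-2k\Phi}$.

For every $\Phi\in C(Y)$ these norms have the Bernstein--Markov property
\begin{equation}\label{BM}
\max_Y|u|e^{-k\Phi}\le e^{o(k)}\|u\|_{k\Phi},\qquad u\in\cP_k .
\end{equation}
Indeed, suppose that the maximum equals $1$ and is attained at $z_0$. Then $|u|\le e^{kU^\Phi}$ on $X$. Given $\e>0$, upper semicontinuity gives $U^\Phi\le\Phi(z_0)+\e$ on a ball about $z_0$ whose radius does not depend on $z_0$. By Cauchy's estimate, $|u|\ge|u(z_0)|/2$ on a ball of radius $c_\e e^{-k\e}$. Since $F$ is fat, this ball meets $Y$ in a set of measure at least $c'_\e e^{-dk\e}$. This proves \eqref{BM}.

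The substitution $\zeta_j=e^{iz_j/L}$ identifies $\cP_k$, up to a monomial factor, with the polynomials of degree at most $(d+1)qLk$. It identifies $U^\Phi$, up to a constant factor and a pluriharmonic term, with the weighted extremal function of a non-pluripolar compact set. In view of \eqref{BM}, Theorems A and B of Berman and Boucksom \cite{BB} apply on projective space. In our notation they say the following. \emph{There is a non-decreasing functional $\cE$ on $C(Y)$ such that, for all $\Phi,\Phi',\chi\in C(Y)$,}
\begin{gather}
\lim_{k\to\infty}\frac1{2k^{d+1}}\log\frac{\vol\{u\in\cP_k:\|u\|_{k\Phi}\le1\}}{\vol\{u\in\cP_k:\|u\|_{k\Phi'}\le1\}}=\cE(\Phi)-\cE(\Phi'),\label{BB1}\\
\frac d{dt}\,\cE(\Phi+t\chi)\Big|_{t=0}=\int_Y\chi\,\MA(U^\Phi).\label{BB2}
\end{gather}
Here $\vol$ is any Lebesgue measure on $\cP_k$.

On $\cP_k$ we introduce the positive definite form
\[
Q_k[u]:=\sum_{j=1}^ne^{-2kw(y_j)}\int_{T_j}|u|^2\,dx .
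\]

\begin{lemma}\label{lmper}
Let $\phi_\pm\in C(F)$. Put $\Phi:=\min\{\phi_+,\phi_-\}$ on $F$, $\Phi:=w(y_j)$ on $T_j$, and $\mu:=\MA(U^\Phi)$. Let $\iota_k$ be the index on $\cP_k$ of the form
\[
\int_F\big(e^{-2k\phi_+}-e^{-2k\phi_-}\big)|u|^2dx-Q_k[u].
\]
Then
\begin{align*}
\liminf_{k\to\infty} k^{-d}\iota_k&\ge\mu(\{x\in F:\phi_+<\phi_-\}),\\
\limsup_{k\to\infty} k^{-d}\iota_k&\le\mu(\{x\in F:\phi_+\le\phi_-\}).
\end{align*}
\end{lemma}

\begin{proof}
Write the form as $Q^+-Q^-$, where $Q^+[u]=\int_Fe^{-2k\phi_+}|u|^2$. Let $e^{2kl_i}$ be the eigenvalues of $Q^+$ relative to $Q^-$, and put $f_k(t):=k^{-d}\sum_i(l_i+t)_+$. Since $\iota_k=\#\{i:l_i>0\}$, for $t>0$ we have
\begin{equation}\label{slope}
\frac{f_k(0)-f_k(-t)}t\le k^{-d}\iota_k\le\frac{f_k(t)-f_k(0)}t .
\end{equation}

Let $\Phi_t:=\min\{\phi_+-t,\phi_-\}$ on $F$ and $\Phi_t:=\Phi$ on the tori. The form $e^{2kt}Q^++Q^-$ lies between $\|u\|_{k\Phi_t}^2$ and $2\|u\|_{k\Phi_t}^2$. Its determinant relative to $Q^-$ is $\prod_i(1+e^{2k(l_i+t)})$, and the volume of its unit ball is inversely proportional to this determinant. As $\dim\cP_k=O(k^d)$, formula \eqref{BB1} gives
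\[
f_k(t)-f_k(0)\to\cE(\Phi)-\cE(\Phi_t),\qquad t\in\R .
\]Let $\chi\in C(Y)$ take values in $[0,1]$ and vanish on the tori. If $\chi=1$ near $\{\phi_+\le\phi_-\}$ in $F$, then $\Phi_t\ge\Phi-t\chi$ for small $t>0$. By \eqref{slope}, \eqref{BB2} and the monotonicity of $\cE$, we get $\limsup k^{-d}\iota_k\le\int\chi\,d\mu$. If instead $\supp\chi\subset\{\phi_+<\phi_-\}$, then $\Phi_{-t}\ge\Phi+t\chi$ for small $t>0$, and $\liminf k^{-d}\iota_k\ge\int\chi\,d\mu$. It remains to optimize over $\chi$.
\end{proof}

\subsection{Comparison with the periodic problem}

We need a sampling inequality with an exponentially small error. Its proof uses a cut-off function of Ehrenpreis type.

\begin{lemma}\label{lmsam}
Let $f\in L_2(\R^d)$ be supported in a cube with side $\ell$ and edges parallel to the axes. Let $\rho,s>0$ and $m\in\mathbb N$, and put
\[
\Gamma:=\frac{2\pi}{\ell+2\rho}\,\Z^d,\qquad \tau:=(\ell+\rho)^{d/2}\Big(\frac{2m}{\rho s}\Big)^m .
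\]
Then for every $\xi\in\R^d$
\begin{align}
|\hat f(\xi)|&\le\sum_{\zeta\in\Gamma,\ |\zeta-\xi|_\infty\le s}|\hat f(\zeta)|+\tau\|f\|,\label{s1}\\
|\hat f(\xi)|&\le(\ell+\rho)^d\int_{|\zeta-\xi|_\infty\le s}|\hat f(\zeta)|\,d\zeta+\tau\|f\|.\label{s2}
\end{align}
\end{lemma}

\begin{proof}
We may centre the cube at the origin. Let $I$ be the indicator of the centred cube with side $\ell+\rho$. Let $\vartheta$ be its convolution with $m$ copies of the uniform probability density on the centred cube with side $\rho/m$. Then $\vartheta=1$ on $\supp f$, and $\vartheta$ is supported in the centred cube with side $\ell+2\rho$. Furthermore $|\hat\vartheta|\le(\ell+\rho)^d$, and
\[
|\hat\vartheta(\xi)|\le(2m/\rho s)^m|\hat I(\xi)|\quad\text{for }|\xi|_\infty>s .
\]
In the identity $f=\vartheta f$ we represent the last factor either by its Fourier series on the largest cube or by its Fourier integral. This gives
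\[
\hat f(\xi)=(\ell+2\rho)^{-d}\sum_{\zeta\in\Gamma}\hat f(\zeta)\hat\vartheta(\xi-\zeta)
=(2\pi)^{-d}\int\hat f(\zeta)\hat\vartheta(\xi-\zeta)\,d\zeta .
\]
In both expressions the part with $|\zeta-\xi|_\infty>s$ is at most $\tau\|f\|$, by the Cauchy--Schwarz inequality and Parseval's identity.
\end{proof}

Consider the operators $J=\one_Fg_k(D):L_2(\R^d)\to L_2(F)$ and $J':(\cP_k,Q_k)\to L_2(F)$, the latter being restriction to $F$. The operators $G_k:=JJ^*$ and $H_k:=J'J'^*$ in $L_2(F)$ have the forms
\begin{align*}
G_k[f]&=(2\pi)^{-d}\int_{kS}e^{-2k\psi(\xi/k)}|\hat f(\xi)|^2d\xi,\\
H_k[f]&=(2\pi L)^{-d}\sum_{\xi\in kP\cap L^{-1}\Z^d}\frac{|\hat f(\xi)|^2}{\Theta_k(\xi)},
\end{align*}
where $\Theta_k(\xi):=\sum_{j\le n}e^{-2y_j\cdot\xi-2kw(y_j)}$. Note that
\begin{equation}\label{Th}
e^{2k\psi_n(\xi/k)}\le\Theta_k(\xi)\le n\,e^{2k\psi_n(\xi/k)} .
\end{equation}

\begin{lemma}\label{lmcomp}
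Let $\e,M>0$. For every sufficiently small $\theta>0$ there is $n_0$ with the following property. If $n\ge n_0$, $L\ge L_0(n)$ and $k\ge k_0(n,L)$, then
\[
G_k\le e^{\e k}H_k+e^{-Mk},\qquad H_{k'}\le e^{\e k}G_k+e^{-Mk},\qquad k':=\lfloor(1-\theta)k\rfloor .
\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lmsam} with a fixed cube containing $F$, and with $\ell+2\rho=2\pi L$, $m=k$ and $s=\delta k$. Here $\delta$ is chosen after $n$ and before $L$. Then $\tau=C_L(2/\rho\delta)^k$. By taking $L$ large we make $\tau$ decay faster than any prescribed exponential in $k$.

Choose $\delta$ so small that $S+[-\delta,\delta]^d\subset P$ and $\psi_n$ changes by at most $\e/4$ over $|\cdot|_\infty$-distances at most $\delta$. If $\xi\in kS$ and $|\zeta-\xi|_\infty\le\delta k$, then \eqref{Th} and $\psi_n\le\psi$ give
\[
e^{-2k\psi(\xi/k)}\le n\,e^{\e k/2}/\Theta_k(\zeta).
\]
We square \eqref{s1}, multiply by $e^{-2k\psi(\xi/k)}$ and integrate over $kS$. The Cauchy--Schwarz inequality and the integration cost only a power of $k$, and the first inequality follows.

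For the second one, take $\theta$ so small that $|(1-\theta)\psi(\xi)-\psi((1-\theta)\xi)|\le\e/16$ on $S$. Put $S':=(1+\theta)S$, so that $(1-\theta)S'$ lies in the interior of $S$. By monotone convergence and compactness, for large $n$
\begin{align*}
(1-\theta)\psi_n(\xi)&\ge M&&\text{on }P\setminus S',\\
(1-\theta)\psi_n(\xi)&\ge\psi((1-\theta)\xi)-\e/8&&\text{on }S'.
\end{align*}
By Parseval's identity, the terms of $H_{k'}[f]$ with $\xi\notin k'S'$ contribute at most $\frac12e^{-Mk}\|f\|^2$. Let $\xi\in k'S'$ and $|\zeta-\xi|_\infty\le\delta k$. The point $\zeta/k$ is within $\delta+o(1)$ of $(1-\theta)\xi/k'$. Hence, for small $\delta$ and large $k$, it lies in $S$ and
\[
1/\Theta_{k'}(\xi)\le Ce^{\e k/2}e^{-2k\psi(\zeta/k)} .
\]
We square \eqref{s2}, divide by $\Theta_{k'}(\xi)$ and sum over these $\xi$. This gives the second inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thW}}

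For a bounded operator $G\ge0$ in $L_2(F)$ and a bounded real function $b$, put
\[
\fn(G,b):=\ind\big(G^{1/2}bG^{1/2}-1\big).
\]
By polar decomposition, $\fn_k=\fn(G_k,b_k)$, and $\fn(H_k,b)$ is the index of $\int_Fb|u|^2-Q_k[u]$ on $\cP_k$.

The quantity $\fn(G,b)$ is non-decreasing in $b$. It is also non-decreasing in $G$, because $G\le G'$ implies $G^{1/2}=G'^{1/2}C$ with a contraction $C$. For $t>0$ we have $\|(G+t)^{1/2}-G^{1/2}\|\le t^{1/2}$, and therefore
\[
\fn(G+t,b)\le\fn(G,2b)\quad\text{if}\quad\big(2\|G\|^{1/2}t^{1/2}+t\big)\sup|b|\le\tfrac12 .
\]
For large $k$ the numbers $\|G_k\|$, $\|H_k\|$ and $\sup|b_k|$ are at most $e^{C_0k}$. Here $C_0>0$ does not depend on $n$ and $L$, since $\psi_n\ge\psi_1$. We fix $M:=4C_0+4$.

For each $\e\in(0,1)$ we choose the parameters in the following order. First we take $\theta\le\e/8$ with $\theta\max|\phi|\le\e/8$, then $n\ge1/\e$, and then $L$, so that Lemmas~\ref{lmenv} and~\ref{lmcomp} both apply. For large $k$ we obtain
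\begin{equation}\label{sand}
\fn\big(H_{k'},\tfrac12e^{-\e k}b_k\big)\le\fn_k\le\fn\big(H_k,2e^{\e k}b_k\big).
\end{equation}
Below we apply Lemma~\ref{lmper} to functions $\phi_\pm$ with $|\min\{\phi_+,\phi_-\}-\phi|\le\e$, and denote the resulting measure by $\mu_\e$. Lemma~\ref{lmenv}, \eqref{Un} and (M1) show that
\begin{equation}\label{weak}
\mu_\e\to\nu\quad\text{weakly on }\mathcal B\text{ as }\e\to0 .
\end{equation}

\medskip\noindent\emph{Upper bound.} Let $Z\subset O_-$ be compact. Take a continuous $\chi:F\to[0,1]$ with $\chi=1$ on $Z$ and $\supp\chi\subset O_-$, and put
\[
\phi_-:=\phi+\e,\qquad\phi_+:=\phi-\e+3\e\chi .
\]
Considering $\supp\chi$ and its complement separately, we see from \eqref{b} that for large $k$
\[
2e^{\e k}b_k\le e^{-2k\phi_+}-e^{-2k\phi_-}\quad\text{on }F.
\]
Hence \eqref{sand} and Lemma~\ref{lmper} give $\limsup k^{-d}\fn_k\le\mu_\e(\{x\in F:\chi\le2/3\})$.

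On $F$ the measure $\mu_\e$ is carried by the set where $U^\Phi=\Phi$. There $\phi\le w_n(0)+\e$, by \eqref{vwn}. Since $w_n(0)\to w(0)$, for any $t>0$ and all small $\e$ we may replace the last set by the compact set
\[
\{x\in F:\ \chi\le2/3,\ \phi\le w(0)+t\}.
\]
By \eqref{weak}, $\limsup k^{-d}\fn_k$ is at most the $\nu$-measure of this set, which is disjoint from $Z$. We let $t\to0$ and let $Z$ exhaust $O_-$.

\medskip\noindent\emph{Lower bound.} Let $Z$ be a compact subset of $\{x\in O_+:\phi<w(0)\}$. The function $U_1$ is upper semicontinuous and $U_1\le\phi$ on $F$. Hence $Z$ has an open neighbourhood $\mathcal N$, with closure in $\mathcal B$, such that $\overline{\mathcal N}\cap F\subset O_+$ and $U_1\le w-t$ on $\mathcal N$ for some $t>0$. Take a continuous $\chi:F\to[0,1]$ with $\chi=1$ on $\overline{\mathcal N}\cap F$ and $\supp\chi\subset O_+$, and put
\[
\phi_+:=\phi+\e,\qquad\phi_-:=\phi-\e+3\e\chi .
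\]
We have $|k\phi-k'\phi|\le\e k/8+O(1)$ and $2k'\ge7k/4-2$. Therefore \eqref{b} gives, for large $k$,
\[
\tfrac12e^{-\e k}b_k\ge e^{-2k'\phi_+}-e^{-2k'\phi_-}\quad\text{on }F.
\]
Since $\phi_+<\phi_-$ on $\mathcal N\cap F$, Lemma~\ref{lmper} and \eqref{sand} yield
\[
\liminf k^{-d}\fn_k\ge(1-\theta)^d\mu_\e(\mathcal N\cap F).
\]
For $\e<t$ we have $U^\Phi\le U_1+\e<w$ on $\mathcal N$. So $\mu_\e$ does not charge the tori there, and $\mu_\e(\mathcal N\cap F)=\mu_\e(\mathcal N)$. By \eqref{weak}, $\liminf k^{-d}\fn_k\ge\nu(\mathcal N)\ge\nu(Z)$. We take the supremum over $Z$.

\medskip\noindent\emph{Equality of the bounds.} An algebraic hypersurface is pluripolar, so it is $\nu$-null by (M2). Let $Z_0:=\{x\in F:\phi=w(0)\}$ have zero Lebesgue measure. By (M4), $\nu$ does not charge $Z_0\cap\{U<w\}$. By (M3), $\nu(Z_0\cap\{U=w\})\le\MA(w)(Z_0)$. The measure $\MA(w)$ is invariant under real translations, so its restriction to $\R^d$ is a multiple of Lebesgue measure. Hence $\nu(Z_0)=0$, and the theorem is proved.

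\subsection{Proof of Theorem~\ref{thTF}}

We apply Theorem~\ref{thW} with $\psi=0$, $\phi=-t$, $b_k=e^{2kt}\one_F$, $O_+=F$ and $O_-=\emptyset$. Here $w(y)=h_S(-y)$, and the reflection $z\mapsto\bar z$ identifies $\nu(F)$ with $M_t(F,S)$. This proves the first claim. The eigenvalues in question are the squared singular values of the integral operator with kernel $(k/2\pi)^{d/2}e^{ikx\cdot\xi}$ on $F\times S$. Transposition interchanges $F$ and $S$ and preserves singular values, which gives the second claim.

\section{Exponentially decaying symbols}

In this section we prove Theorem~\ref{thE}. Since $N(\lambda)=\ind(A-W-\eta)$, for every measurable set $B$ we have
\begin{equation}\label{low}
N(\lambda)\ge\ind\big(\one_B(A-W-\eta)\one_B\big).
\end{equation}
The next lemma is a converse estimate.

\begin{lemma}\label{lmred}
Let $\Omega$ be a bounded set containing a neighbourhood of $K$. There is a constant $C$ such that, with $\tilde a:=\hat a+C\hat a^2$ and for all $\lambda$,
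\[
N(\lambda)\le\ind\big(\one_\Omega(\tilde a(D)-W-\eta)\one_\Omega\big)+C .
\]
\end{lemma}

\begin{proof}
Choose $m<V_{\max}$ such that $a_{\max}\le m$ and $V\le m$ outside $\Omega$. Put $V':=\min\{V_+,m\}$ and $B:=A_++V'$. The operator $A_+V'$ is compact, so $B^2\le mB$ up to a compact operator. Hence the essential spectrum of $B$ lies in $[0,m]$. Put $c:=(V_{\max}-m)/2$. On a subspace of finite codimension in $L_2(\R^d\setminus\Omega)$ we then have
\[
((A-W)f_2,f_2)\le((B-V_{\max})f_2,f_2)\le-c\|f_2\|^2 .
\]
Let $f=f_1+f_2$, with $f_1\in L_2(\Omega)$ and $f_2$ in this subspace. Since $2|(Af_1,f_2)|\le c^{-1}\|Af_1\|^2+c\|f_2\|^2$, we obtain
\[
((A-W-\eta)f,f)\le\big((A+c^{-1}A^2-W-\eta)f_1,f_1\big).
\]
The claim follows.
\end{proof}

In each of Theorems~\ref{thE}--\ref{thF}, the function $\tilde a$ satisfies the same sign and decay assumptions as $\hat a$. As $N$ is monotone, it suffices to prove Theorem~\ref{thE} for integer $\lambda=k$.

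\subsection{Proof of the first part of Theorem~\ref{thE}}

Let $F$ be a fat set. Take $S=\{p\le2\}$, $\psi=p$ and $\phi=-1$. Then $\hat a=e^{o(k)}g_k^2$ uniformly on $kS$, and $\hat a\le e^{-3k}$ outside $kS$ for large $k$. Hence $\ind(\one_F(A-\eta)\one_F)$ lies between two numbers $\fn_k$ with $b_k=e^{2k+o(k)}\one_F$. By Theorem~\ref{thW}, it equals $\nu(F)k^d+o(k^d)$.

Put $p^\circ(y):=\max_{p(\xi)\le1}(-y\cdot\xi)$. Then $\cT_p=\{p^\circ<1\}$ and $w=2(p^\circ-1)_+$. Every function admissible for $U$ is admissible for $\omega_F$. Conversely, let $v$ be admissible for $\omega_F$. The function equal to $\max\{v,2(p^\circ-1)\}$ in $\cT_p$ and to $2(p^\circ-1)$ outside $\cT_p$ is psh and admissible for $U$. Thus $U=\omega_F$ in $\cT_p$, and $\nu(F)=\Cp(F,\cT_p)$.

Taking $F=K$ and using \eqref{low}, we get the lower bound. For the upper bound we apply Lemma~\ref{lmred} with $\Omega=F$, where $F$ is a finite union of equal closed cubes forming a small neighbourhood of $K$. This gives
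\[
\limsup\lambda^{-d}N(\lambda)\le\Cp(F,\cT_p).
\]
Given $\e>0$, upper semicontinuity shows that $\omega_K-\e\le\omega_F\le\omega_K$ once $F$ is close enough to $K$. By (M4), the measures $\MA(\omega_F)$ and $\MA(\omega_K)$ are carried by $F$ and $K$. Hence (M1) gives $\Cp(F,\cT_p)\to\Cp(K,\cT_p)$ as $F$ shrinks to $K$.

\subsection{Proof of the second part of Theorem~\ref{thE}}

Here position and momentum change places. After a translation, $0$ is an interior point of $K$. The Fourier transform and a dilation show that $\eta^{-1}\one_KA\one_K$ is unitarily equivalent to
\[
\one_{kS}(D)\,e^{2k}\hat a(kx)\,\one_{kS}(D),\qquad S:=-K .
\]
Let $F$ be a closed ball containing $\{p\le2\}$. The part of the multiplier outside $F$ tends to zero uniformly. So the number of eigenvalues greater than $1$ lies between the numbers $\fn_k$ for $\frac12b_k$ and $2b_k$, where $b_k(x):=e^{2k}\hat a(kx)\one_F(x)$.

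Condition \eqref{b} holds with $\phi=p-1$ and $O_\pm=\{x\in F\setminus\{0\}:\pm\sigma>0\}$. We take $\psi=0$, so that $w=h_K$ and $w(0)=0$. The constraint $v\le p-1$ holds automatically on $\R^d\setminus F$, so \eqref{U} is the function $U$ in the statement. The set $\{p=1\}$ has zero Lebesgue measure by homogeneity. Hence the two bounds in Theorem~\ref{thW} coincide, and \eqref{low} gives the required lower bound.

For the upper bound we use Lemma~\ref{lmred} with $\Omega=(1+\e)K$. The same argument gives
\[
\limsup\lambda^{-d}N(\lambda)\le\MA(U_\e)(Z),\qquad Z:=\{x\in F\setminus O_-:\ p\le1\},
\]
where $U_\e$ is the envelope for $(1+\e)K$. The function $(1+\e)^{-1}U_\e-\e$ is admissible for $U$, and $U\le U_\e$. Hence $U_\e\to U$ locally uniformly as $\e\to0$. Since $Z$ is compact, (M1) gives $\limsup_{\e\to0}\MA(U_\e)(Z)\le\MA(U)(Z)$. This equals the lower bound, and Theorem~\ref{thE} is proved.

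\section{Slower and faster decay of the symbol}

\subsection{Proof of Theorem~\ref{thS}}

Put $R:=\lambda^{1/\gamma}$ and $\Sigma_t:=\{p\le t\}$, and fix a small $\e>0$. For large $\lambda$ we have $\hat a\ge2\eta$ on $R\Sigma_{1-\e}$. By \eqref{low}, $N(\lambda)$ is at least the number of eigenvalues greater than $1/2$ of
\[
B:=\one_K\one_{R\Sigma_{1-\e}}(D)\one_K .
\]
We use the classical trace argument, see \cite{La}. Clearly $0\le B\le1$ and $\tr B=(2\pi)^{-d}R^d|K||\Sigma_{1-\e}|$. If $\mathcal K$ is the convolution kernel of $\one_{\Sigma_{1-\e}}(D)$, then
\[
\tr B^2=R^d\int|K\cap(K+x/R)|\,|\mathcal K(x)|^2dx=\tr B+o(R^d).
\]
Hence $B$ has $\tr B+o(R^d)$ eigenvalues greater than $1/2$. Letting $\e\to0$, we get the lower bound.

For the upper bound, let $\Omega$ be a neighbourhood of $K$ made of finitely many non-overlapping cubes with a common side $\ell$, such that $|\Omega|\le|K|+\e$. For large $\lambda$,
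\[
\tilde a\le C\one_{R\Sigma_{1+\e}}+\eta/2 .
\]
We apply Lemma~\ref{lmsam} with $\rho=\e\ell$, $s=\e R$ and $m=\lfloor\rho s/6\rfloor$. For each of the cubes $Q$, we require the Fourier transform of $\one_Qf$ to vanish at all points of $\Gamma$ in $R(\Sigma_{1+\e}+[-\e,\e]^d)$. The number of these conditions is at most
\[
(1+o(1))(2\pi)^{-d}(1+2\e)^d\,|\Omega|\,\big|\Sigma_{1+\e}+[-2\e,2\e]^d\big|\,R^d .
\]
If $f\in L_2(\Omega)$ satisfies them, then \eqref{s1} gives $|\hat f|\le C3^{-m}\|f\|$ on $R\Sigma_{1+\e}$. Since $\gamma<1$, we have $m/\lambda\to\infty$. Hence $(\tilde a(D)f,f)\le\eta\|f\|^2$ for large $\lambda$. We apply Lemma~\ref{lmred} and let $\e\to0$.

\subsection{Proof of Theorem~\ref{thF}}

\begin{lemma}\label{lmtay}
Let $B_r$ and $B_R$ be balls of radii $r$ and $R$, and put $c:=rR$ and $B:=\one_{B_r}\one_{B_R}(D)$. There is $C=C(d)$ such that the following holds for all $n\in\mathbb N$.
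\begin{enumerate}
\item $B$ is within $Cc^{d/2}c^n/n!$ of an operator of rank at most $\binom{n+d}d$.
\item If $n\ge Cc$, then at least $\binom{n+d}d$ singular values of $B$ are no less than $C^{-n}c^{d/2}c^n/n!$.
\end{enumerate}
\end{lemma}

\begin{proof}
The singular values of $B$ are those of $(c/2\pi)^{d/2}T$, where $T$ has the kernel $e^{icx\cdot\xi}$ on $B_1\times B_1$. Taylor's formula gives the first claim.

For the second, let $f=\sum f_\alpha x^\alpha$ be a polynomial of degree at most $n$ with $\|f\|_{L_2(B_1)}=1$. We use the elementary bound $\sum|f_\alpha|\le C_1^n\|f\|_{L_2(B_1)}$ for such polynomials. Put $m_\alpha:=\int_{B_1}x^\alpha f\,dx$. Since $\sum\bar f_\alpha m_\alpha=1$, some $\alpha$ with $|\alpha|\le n$ has $|m_\alpha|\ge C_1^{-n}$.

The coefficient of $\xi^\alpha$ in the Taylor series of $Tf$ is $(ic)^{|\alpha|}m_\alpha/\alpha!$. For $n\ge ec$ its modulus is at least $C_1^{-n}c^n/n!$. Hence the Taylor polynomial of $Tf$ of degree $2n-1$ has norm at least $C_1^{-3n}c^n/n!$ in $L_2(B_1)$. The remainder has norm at most
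\[
C_2c^{2n}/(2n)!\le C_2(ec/n)^nc^n/n!.
\]
For $n\ge Cc$ with $C$ large, this is less than half of the preceding bound.
\end{proof}

We prove the lower bound first. Fix a small $\e>0$, and put $r:=\lambda^{-1/\beta-\e}$ and $R:=\lambda^{1/\gamma-\e}$. For large $\lambda$ we have $W\le\eta$ on some ball of radius $r$, and $\hat a\ge e^{-2\e\lambda}$ for $|\xi|\le R$. By \eqref{low}, $N(\lambda)$ is at least the number of singular values of $B$ greater than $\sqrt2\,e^{-(1-\e)\lambda}$. Here $c=\lambda^{\kappa-2\e}$. Take
\[
n:=\left\lfloor\frac{(1-2\e)\lambda}{(1-\kappa+2\e)\log\lambda}\right\rfloor .
\]
Then $n/c\to\infty$ and $C^{-n}c^{d/2}c^n/n!=e^{-(1-2\e+o(1))\lambda}$. Lemma~\ref{lmtay} gives $N(\lambda)\ge n^d/d!$, and we let $\e\to0$.

For the upper bound, Lemma~\ref{lmred} reduces the problem to counting the singular values greater than $1$ of
\[
\one_\Omega(W+\eta)^{-1/2}\,\tilde a(D)^{1/2},
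\]
where $\Omega$ is a ball. We approximate this operator, with error $o(1)$, by an operator of finite rank.

Suppose that $\beta<\infty$, and let $\Omega$ be the unit ball about $x_0$. Take a large integer $J$, and put $\e:=1/J$ and $r_j:=\lambda^{-j\e/\beta}$. We split $\Omega$ into the shells $E_j=\{r_{j+1}\le|x-x_0|<r_j\}$, $0\le j\le J-2$, and the ball $E_{J-1}$ of radius $r_{J-1}$. For large $\lambda$ we have $(W+\eta)^{-1/2}\le e^{\Lambda_j}$ on $E_j$, where
\[
\Lambda_j:=\lambda^{(j+3/2)\e}\quad(j\le J-2),\qquad\Lambda_{J-1}:=\lambda .
\]
Moreover, $\tilde a^{1/2}\le e^{-2\Lambda_j}$ for $|\xi|>R_j:=\Lambda_j^{1/\gamma}\lambda^\e$. Thus these frequencies contribute $o(1)$ to the $j$-th piece. To the remaining part we apply the first claim of Lemma~\ref{lmtay} with
\[
c_j=r_jR_j=\lambda^{j\e\kappa+O(\e)} .
\]
As $\kappa<1$, for small $\e$ all $c_j$ are at most $\lambda^{1-\e}$.

For $j\le J-2$ we have $\Lambda_j\le\lambda^{1-\e/2}$. The choice $n=\lceil\lambda^{1-\e/3}\rceil$ then gives error $o(1)$ and rank $o((\lambda/\log\lambda)^d)$. For the last piece $c_{J-1}=\lambda^{\kappa+O(\e)}$, and error $o(1)$ is reached with
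\[
n=(1+O(\e))\frac{\lambda}{(1-\kappa)\log\lambda}.
\]
The total rank is $(1+o(1))n^d/d!$ with this $n$, and we let $\e\to0$.

If $\beta=\infty$, we treat the whole of $\Omega$ as the last piece, with a fixed radius. This completes the proof of Theorem~\ref{thF}.

\end{document}
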